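\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}[thm]
\newtheorem*{question*}{Question}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dW}{\mathrm{d}_W}
\newcommand{\eps}{\varepsilon}

\title{IC-rigid diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

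\begin{document}

\begin{abstract}
A homeomorphism of a compact metric space $X$ is \textit{IC-rigid}, in the sense of Kra and Schmieding, if every invariant random compact subset of $X$ is almost surely finite or equal to $X$. The first IC-rigid homeomorphisms, found by Kanigowski, Kasprzak and Lorenzo-Laguno, are subshifts.

We construct IC-rigid $C^\infty$ volume-preserving diffeomorphisms of the two-torus, and of its product with an arbitrary closed connected manifold. We classify all their invariant random compacts. We also show that most iterates of any compact set are either almost dense or close to a set of bounded cardinality, uniformly in the set.
\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$. It acts on the space $\K(X)$ of nonempty compact subsets of $X$, which is compact in the Hausdorff metric. Kra and Schmieding \cite{KS1} call an invariant Borel probability measure on $\K(X)$ an \textit{invariant random compact} (IRC). They call the system \textit{IC-rigid} if, for every IRC, almost every set is finite or equal to $X$. Closed invariant sets, fibers of factor maps and orbit segments of commuting flows all give rise to IRCs, so IC-rigidity restricts all of them at once.

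On manifolds, IC-rigidity is known for actions of large groups and semigroups. Examples include irreducible subgroups of $\mathrm{SL}_d(\Z)$ with connected Zariski closure and the multiplicative semigroup $\mathbb N$ acting on the circle \cite{KS2}; see also \cite{FS} for homogeneous spaces and \cite{Sch} for a partial result on $\times p,\times q$. Kra and Schmieding asked whether an abelian group, and in particular $\Z$, can act IC-rigidly. Kanigowski, Kasprzak and Lorenzo-Laguno \cite{KKL} proved that it can. Their $\Z$-actions are mixing rank-one subshifts, which are zero-dimensional and have a fixed point. Their smooth examples are horocycle flows, for which the definition has to be relaxed to allow finite unions of orbit segments. This suggests the following question.

\begin{question*}
Can a single diffeomorphism of a closed manifold be IC-rigid?
\end{question*}

The usual sources of examples are ruled out (see Remark \ref{rem:obstructions}). Positive entropy is an obstruction. So is a commuting flow, which excludes the time-one maps of horocycle flows and of Fayad's smooth mixing rank-one flows \cite{Fa2}. So is measure-theoretic rigidity, which excludes the classical Anosov--Katok diffeomorphisms \cite{AK}. The answer is nevertheless positive.

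Let $\T=\R/\Z$, and let $N$ be a closed connected manifold, possibly a point. Put $X=\T^2\times N$. Let $m$ be the product of Lebesgue measure and a probability measure on $N$ with a smooth positive density, and let $\Diff(X)$ be the group of $C^\infty$ diffeomorphisms preserving $m$, with the $C^\infty$ topology.

\begin{Main}\label{mainA}
There is an IC-rigid diffeomorphism $T\in\Diff(X)$. It can be chosen arbitrarily close to any conjugate in $\Diff(X)$ of a translation of the factor $\T^2$, and in particular to the identity.
\end{Main}

No circle homeomorphism is IC-rigid, so $\T^d$ carries an IC-rigid diffeomorphism if and only if $d\geq2$. For the maps we construct, the finite random sets can be classified as well.

\begin{Main}\label{mainB}
The diffeomorphism $T$ constructed for Theorem \ref{mainA} is minimal, uniquely ergodic and mixing, and has minimal self-joinings of all orders. Its ergodic IRCs are exactly the point mass at $X$ and the laws of the sets
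\[
\bigcup_{i=1}^k\{T^sz_i:s\in A_i\},
\]
where $k\geq1$, the sets $A_i\subset\Z$ are finite and nonempty, and $z_1,\dots,z_k$ are independent with law $m$.
\end{Main}

We also obtain a statement about the orbit of every compact set. A set is \textit{$r$-dense} if every point of $X$ is at distance at most $r$ from it.

\begin{Main}\label{mainC}
For the same $T$ and every $r>0$ there is an integer $k$ with the following property. For every $\eta>0$ there is $n_0$ such that, for all $K\in\K(X)$ and $n\geq n_0$, the set $T^tK$ is $r$-dense or covered by $k$ closed balls of radius $\eta$ for all but at most $rn$ integers $t\in[0,n)$.
\end{Main}

For instance, along a set of times of density one, the iterates of any continuum accumulate in $\K(X)$ only on singletons and on $X$. The second alternative in Theorem \ref{mainC} cannot be dropped even for continua: a minimal homeomorphism of a space of positive dimension has nontrivial continua all of whose iterates are small \cite{Kato}.

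Joinings describe only finite random sets, and the main difficulty lies with infinite ones. The general criterion of \cite{KKL} passes from joinings to IC-rigidity by assuming that there are no weakly asymptotic pairs, and it is proved there that its hypotheses never hold for an infinite $\Z$-system. Nor can one discard a region of small measure, as is customary in smooth constructions, since a compact set may meet that region at all times.

We obtain $T$ as a limit of conjugates of twist maps $(x,y,w)\mapsto(x+\varphi(y,w),y,w)$. At each step we add a slow drift in $y$, and we delay the orbits inside three thin strips, on which the twist takes two rational values. The result is again conjugate to a twist map. The delay is governed by a function $e^{\Lambda u}$ with $\Lambda$ very large. Its derivative is spread over so many scales that an \emph{arbitrary} subset of a new invariant circle is, most of the time, in one of two states. Either it contains many nearly independent points, or it closely follows boundedly many orbits.

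The overall scheme descends from the method of Anosov and Katok \cite{AK,FH}. Producing mixing by successive shears that act on overlapping ranges of times is an idea of Fayad \cite{Fa1}; see also \cite{FK}. Prescribing the return map of a slow drift by small local perturbations is in the spirit of inverse renormalization \cite{Yoccoz,BGH}. The final alternative, that many time shifts of one orbit are almost dense while few form a set of bounded size, follows the rank-one argument of \cite{KKL}, which builds on \cite{King}. Our proofs use only standard facts from ergodic theory and differential topology.

\subsection*{Plan of the paper}
Section \ref{sec:prelim} fixes notation and gives a criterion for IC-rigidity. Section \ref{sec:aux} contains three lemmas that do not involve the dynamics, of which Lemma \ref{lem:exp} is the key one. In Section \ref{sec:twist} we study slow drifts of twist maps. Section \ref{sec:step} is devoted to the inductive step, Proposition \ref{prop:step}. In Section \ref{sec:proofs} we construct $T$ and prove Theorems \ref{mainA}, \ref{mainB} and \ref{mainC}.

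\section{Preliminaries}\label{sec:prelim}

\subsection{Measures and joinings}
Points of $X$ are written $z=(x,y,w)$ with $w\in N$, and $\|\cdot\|$ is the distance to the nearest integer. We give $N$ a Riemannian metric of diameter at most $1$, and we use the maximum metric on all products, including $X$. The letter $C$ denotes an absolute constant that may change from line to line.

For probability measures on $X^k$ or $\K(X)$, put
\[
\dW(\nu,\nu')=\sup\Big\{\Big|\int g\,d\nu-\int g\,d\nu'\Big|:g\text{ is $1$-Lipschitz}\Big\}.
\]
This metric is convex, is bounded by $1$, and induces the weak$^*$ topology. It satisfies $\dW(\bigotimes\nu_i,\bigotimes\nu_i')\leq\sum\dW(\nu_i,\nu_i')$. Closeness of measures always refers to $\dW$. Maps of $X$ act diagonally on $X^k$.

For $F\in\Diff(X)$, let $\Delta(F)$ be the law of $(z,Fz)$, where $z$ has law $m$. A \textit{$k$-fold self-joining} of $T\in\Diff(X)$ is a $T$-invariant measure on $X^k$ with all marginals equal to $m$.

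\begin{defn}[Minimal self-joinings]
The map $T$ has minimal self-joinings of all orders if, for each ergodic self-joining, the coordinates split into independent blocks, and any two coordinates in one block are almost surely related by a fixed power of $T$.
\end{defn}

\subsection{IC-rigidity}
For $r,\eta>0$ and $k\geq2$, let $\cB(r,k,\eta)$ be the family of those $K\in\K(X)$ that are not $r$-dense and contain $k$ points at mutual distances greater than $\eta$. It is open, and
\begin{equation}\label{eq:closure}
\overline{\cB(2r,k,2\eta)}\subset\cB(r,k,\eta).
\end{equation}
By the pigeonhole principle,
\begin{equation}\label{eq:union}
K_1\cup\dots\cup K_M\in\cB(r,Mk,\eta)\quad\Longrightarrow\quad K_i\in\cB(r,k,\eta)\text{ for some }i.
\end{equation}

\begin{prop}\label{prop:criterion}
Suppose that for all $r,\gamma>0$ there is $k$ such that $\nu(\cB(r,k,\eta))\leq\gamma$ for every $\eta>0$ and every IRC $\nu$ of $T$. Then $T$ is IC-rigid and satisfies the conclusion of Theorem \ref{mainC}.
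\end{prop}

\begin{proof}
As $\eta$ decreases to $0$, the families $\cB(r,k,\eta)$ increase, and their union contains every infinite set that is not $r$-dense. These sets therefore have measure at most $\gamma$ for every $\gamma$. Letting $r\to0$ gives IC-rigidity.

Now take the $k$ corresponding to $(r/2,r/2)$. A set that is neither $r$-dense nor covered by $k$ closed balls of radius $\eta$ lies in $\cB(r,k,\eta)$. If Theorem \ref{mainC} failed for some $\eta$, a limit of empirical measures along longer and longer orbit segments in $\K(X)$ would be an IRC giving mass at least $r$ to the closure of $\cB(r,k,\eta)$. This contradicts \eqref{eq:closure}.
\end{proof}

\begin{rem}\label{rem:obstructions}
We justify the obstructions named in the introduction. Suppose that $\mu$ is ergodic with positive entropy. Choose a nonempty open set $O$ with $\mu(O)<1$ such that the partition $\{O,O^c\}$ has entropy less than that of $\mu$. The conditional measures over the factor it generates are nonatomic. Their supports form an IRC of infinite sets that miss $O$ with positive probability.

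If $T$ commutes with a smooth flow and preserves a measure not carried by the fixed points of the flow, then short orbit segments violate IC-rigidity. Rigid systems are treated in \cite{KS1}. Finally, a circle homeomorphism either has an infinite proper closed invariant set or is conjugate to a rotation, and a rotation preserves the law of a random arc.
\end{rem}

\section{Auxiliary lemmas}\label{sec:aux}
From now on $0<\delta\leq1/100$, and $I_\delta=[\delta,1-\delta]$ is viewed as a subset of $\R$ or of $\T$.

\begin{lem}\label{lem:sample}
For every $r>0$ there is $C_r\geq1$ with the following property. Let $z_1,\dots,z_M$ be random points of $X$ such that the law of $(z_i,z_j)$ is within $a$ of $m\otimes m$ whenever $i\neq j$. Then $\{z_1,\dots,z_M\}$ fails to be $r$-dense with probability at most $C_r(a+1/M)$.
\end{lem}

\begin{proof}
Choose finitely many Lipschitz functions $g:X\to[0,1]$ with positive integrals such that every ball of radius $r$ contains the support of one of them. Expanding the square gives
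\[
\mathbb E\Big(\frac1M\sum_ig(z_i)-\int g\,dm\Big)^2\leq\frac1M+2a\,\mathrm{Lip}(g).
\]
If the set is not $r$-dense, one of the functions vanishes on it. Apply Chebyshev's inequality and sum over the functions.
\end{proof}

In the next lemma it is essential that one function works for all sets $Z$.

\begin{lem}\label{lem:exp}
Given $\delta$, $\rho\in(0,1)$ and $L\geq1$, there is a smooth function $A:\T\to\R$ of mean zero with the following property. For every $M\geq2$, every nonempty $Z\subset\T\times\R$, and all $t\in\T$ outside a set of measure at most $2M^3\delta$, one of the following holds:
\begin{itemize}
\item[a)] $Z$ contains $M$ points $(u_i,b_i)$ such that the numbers $b_i+A(u_i+t)$ are at mutual distances at least $L$;
\item[b)] $Z$ is the union of at most $(M-1)^2$ subsets, in each of which any two points satisfy $\|u-u'\|\leq\rho$ and $|A(u+t)-A(u'+t)|\leq\rho$.
\end{itemize}
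\end{lem}

\begin{proof}
Put $\Lambda=8L/(\delta^2\rho)$, and let $A$ be any smooth function of mean zero with $A(u)=e^{\Lambda u}$ on $I_\delta$. Given two points $(u,b)$ and $(u',b')$, let $g(t)=A(u+t)-A(u'+t)$. As long as $u+t$ and $u'+t$ stay in $I_\delta$, we have $g'=\Lambda g$. On an arc where this holds and $|g|\geq\delta\rho/4$, we get $|g'|\geq2L/\delta$. Hence, on such an arc,
\begin{equation}\label{eq:pair}
\Leb\{t:|b-b'+g(t)|<L\}\leq\delta.
\end{equation}

Suppose first that $Z$ contains $M$ points whose first coordinates are more than $\delta$ apart. Outside a set of $t$ of measure at most $2M\delta$, all the $u_i+t$ lie in $I_\delta$. For each pair, the set of $t$ for which both lie in $I_\delta$ consists of at most two arcs, and $|g|\geq\Lambda\delta$ there. By \eqref{eq:pair}, a) holds outside a set of measure at most $2M\delta+M^2\delta\leq2M^3\delta$.

Otherwise $Z$ is the union of at most $M-1$ nonempty pieces, each lying over an arc of length $2\delta$. It suffices to show that, for $t$ outside a set of measure at most $2M^2\delta$, a given piece either satisfies a) or is the union of at most $M-1$ subsets as in b). After a translation we may assume that $|u|\leq\delta$ on the piece. We consider only $t\in[2\delta,1-2\delta]$.

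Let $\gamma\geq0$ be the supremum of $\min_{i\neq j}|u_i-u_j|$ over all $M$-tuples of points of the piece. The piece is the union of at most $M-1$ subsets on which $u$ varies by at most $2\gamma$. These subsets are as in b) whenever
\[
2\gamma\Lambda e^{\Lambda(t+\delta)}\leq\rho.
\]
This settles the case $\gamma=0$. If $\gamma>0$, let $t_0\in\R$ give equality, and choose $M$ points with $|u_i-u_j|\geq\gamma/2$. For $t\geq t_0+2\delta$, each pair of them satisfies
\[
|g(t)|\geq\tfrac12\gamma\Lambda e^{\Lambda(t-\delta)}\geq\rho/4,
\]
so \eqref{eq:pair} applies. In total we have excluded a set of measure at most $4\delta+2\delta+M^2\delta/2\leq2M^2\delta$.
\end{proof}

Let $m_w$ and $m_{y,w}$ be the Lebesgue probability measures on the \textit{torus} $\T^2\times\{w\}$ and on the \textit{circle} $\T\times\{(y,w)\}$. The last lemma is needed only when $N$ is not a point. Statements of this kind go back to \cite{FH,GW}.

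\begin{lem}\label{lem:loop}
For every $\gamma>0$ there is $\Gamma\in\Diff(X)$ of the form $\Gamma(x,y,w)=(x,y,g_y(w))$ such that $\dW(\Gamma_*m_w,m)<\gamma$ for all $w\in N$.
\end{lem}

\begin{proof}
Choose divergence-free vector fields $Y_1,\dots,Y_k$ that span every tangent space of $N$. In dimension at least two they can be built in charts, and on a circle one takes the generator of the measure-preserving rotations. Consider the random diffeomorphism $\exp(t_1Y_1)\circ\dots\circ\exp(t_kY_k)$, with $t$ uniform in $[-1,1]^k$. The image of $w$, as a function of $t$, is a submersion at $t=0$. By compactness, its law dominates a fixed multiple of the volume on a ball of fixed radius about $w$.

Since $N$ is connected, a power of this Markov kernel dominates a multiple of the volume of $N$. The volume is stationary, so the powers converge to it in total variation, uniformly in $w$. We thus obtain a smooth family $\tilde g_t$ of volume-preserving diffeomorphisms, indexed by a cube, such that the law of $\tilde g_t(w)$ is as close to the volume as we wish for all $w$. Take a smooth loop $t(y)$ in the cube such that the law of $(y,t(y))$ is weak$^*$ close to uniform, and put $g_y=\tilde g_{t(y)}$. The conclusion follows because the maps $t\mapsto\tilde g_t(w)$ are equicontinuous.
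\end{proof}

\section{Twist maps and drifts}\label{sec:twist}

\subsection{Admissible twists}
For a smooth function $\varphi:\T\times N\to\R$ and $\theta\in\T$, put
\[
S_\varphi(x,y,w)=(x+\varphi(y,w),y,w),\qquad R_\theta(x,y,w)=(x+\theta,y,w).
\]
Fix a smooth embedding of $N$ in some $\R^l$. Let $\iota:N\to\R^l$ be either this embedding or the zero map, and define
\[
f_\iota(y,w)=(1+y)^{-l-1}+\sum_{i=1}^l\iota_i(w)(1+y)^{-i}.
\]
After scaling the embedding, there is $c_*>0$ such that $c_*\leq-\partial_yf_\iota\leq1/c_*$ on $[0,1]\times N$ in both cases.

\begin{defn}[Admissible function]
The function $\varphi$ is $\delta$-admissible if
\begin{itemize}
\item $\varphi=c_1+c_2f_\iota$ on $I_\delta\times N$, for constants $c_1$ and $c_2\neq0$;
\item $\varphi$ is constant on $[-\delta/2,\delta/2]\times N$;
\item $\int_\T\varphi(y,w)\,dy$ does not depend on $w$.
\end{itemize}
If $\iota$ is the embedding, we call $\varphi$ separating. If $\iota=0$, we also require that $\varphi$ does not depend on $w$, and we call it plain.
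\end{defn}

There are admissible functions of both types with $c_1=0$, $c_2=1$ and mean zero in $y$. To get one, cut off $f_\iota$ and correct its mean with a bump function supported in $(\delta/2,\delta)$.

\begin{defn}[Stage]
A $\delta$-stage is a pair $(H,\varphi)$, with $H\in\Diff(X)$ and $\varphi$ $\delta$-admissible, such that for all $y$ and $w$
\[
\dW(H_*m_w,m)\leq\delta,\qquad\dW(H_*m_{y,w},m)\leq8\delta.
\]
For $s\in\Z$ we denote by $\Delta^s_w$ the law of $(Hz,HS_\varphi^sz)$, where $z$ has law $m_w$.
\end{defn}

Let $\pi(x,y,w)=(y,w)$. The group $\T$ acts on $\T\times N$ by $(y,w)+s=(y+s,w)$. Points $b_1,\dots,b_k\in\T\times N$ are \textit{nonresonant} if $1,\varphi(b_1),\dots,\varphi(b_k)$ are rationally independent. In that case $S_\varphi$ is uniquely ergodic on the product of the circles $\pi^{-1}(b_i)$.

\begin{lem}\label{lem:nonres}
Let $\varphi$ be $\delta$-admissible. Suppose that $b_1,\dots,b_k$ have distinct $y$-coordinates, or that $\varphi$ is separating, $k=2$ and $b_1\neq b_2$. Then $b_1+s,\dots,b_k+s$ are nonresonant for all but countably many of the $s$ for which they all lie in $I_\delta\times N$.
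\end{lem}

\begin{proof}
On each arc of such $s$, a nontrivial integer combination of the functions $\varphi(b_i+s)$ is a rational function of $s$. In the first case its terms have distinct poles. In the second case the poles can cancel only if the $y$-coordinates agree, the coefficients are opposite and $\iota(w_1)=\iota(w_2)$, which is excluded. So the function is nonconstant, and it takes integer values on a countable set.
\end{proof}

\subsection{Drifts}

\begin{defn}[Drift]
A homeomorphism $F$ of $X$ is a $\kappa$-drift of $\varphi$ if it is at uniform distance less than $\kappa$ from $S_\varphi$ and, for some $\eps\in(0,\kappa)$,
\[
d\big(\pi(F^tz),\pi(z)+t\eps\big)<\kappa\qquad\text{for all $z\in X$ and all integers }0\leq t\leq1/\eps.
\]
\end{defn}

This is an open condition on $F$. Call a probability measure on $X^k$ or $\K(X)$ \textit{balanced} if its image under $\pi$ is invariant under the action of $\T$ on $(\T\times N)^k$ or $\K(\T\times N)$.

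\begin{lem}\label{lem:balanced}
Let $(H,\varphi)$ be a $\delta$-stage.
\begin{itemize}
\item[a)] Let $\Omega$ be $X^k$ or $\K(X)$, and let $\gamma>0$. If $\kappa$ is small enough, every probability measure on $\Omega$ invariant under a $\kappa$-drift of $\varphi$ is within $\gamma$ of a balanced $S_\varphi$-invariant measure.
\item[b)] Every balanced $S_\varphi$-invariant measure $\mu$ on $X$ satisfies $\dW(H_*\mu,m)\leq3\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\nu_j$ be invariant under $\kappa_j$-drifts $F_j$ with speeds $\eps_j$, where $\kappa_j\to0$ and $\nu_j\to\nu$. Since $F_j\to S_\varphi$ uniformly, $\nu$ is $S_\varphi$-invariant. For $s\in[0,1]$, the maps $\pi\circ F_j^{\lfloor s/\eps_j\rfloor}$ converge uniformly to $\pi+s$, so $\nu$ is balanced. By compactness this proves a).

In b), $\pi_*\mu=\Leb\otimes\mu'$ for some measure $\mu'$ on $N$. By Lemma \ref{lem:nonres}, the conditional measure of $\mu$ over almost every $(y,w)\in I_\delta\times N$ is $m_{y,w}$. Thus $H_*\mu$ is within $2\delta$ of $\int H_*m_w\,d\mu'(w)$, which is within $\delta$ of $m$.
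\end{proof}

The basic drift is
\begin{equation}\label{eq:E}
E(x,y,w)=\Big(x+\frac1\eps\int_y^{y+\eps}\varphi(s,w)\,ds,\ y+\eps,\ w\Big).
\end{equation}
It makes two points nearly independent as soon as one is ahead of the other by a large number of steps. This number does not depend on $\eps$.

\begin{lem}\label{lem:passage}
Let $(H,\varphi)$ be a $\delta$-stage. For every sufficiently large integer $L$, the following holds for all sufficiently small $\eps$. Let $h\geq\delta/(2\eps)$ be an integer, and let $z=(x,y,w)$ and $z'=(x',y',w')$ satisfy $y,y'\in[\delta,1-\delta-h\eps]$. Let $\lambda$ be the law of $(HE^tz,HE^tz')$, with $t$ uniform in $\{0,\dots,h-1\}$.
\begin{itemize}
\item[a)] If $|y-y'|\geq L\eps$, then $\dW(\lambda,m\otimes m)\leq17\delta$.
\item[b)] If $z'=E^sz$ with $|s|\leq L$, and $h\eps\geq1-9\delta$, then $\dW(\lambda,\Delta^s_w)\leq10\delta$.
\end{itemize}
\end{lem}

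\begin{proof}
If a) fails, there are counterexamples with $\eps_j\to0$ and $|b_j|/\eps_j\to\infty$, where $b_j=y_j'-y_j$. Pass to a subsequence along which $y_j\to y_*$, $b_j\to b$, $w_j\to w$, $w_j'\to w'$, $h_j\eps_j\to a>0$, and the laws of $(E^tz_j,E^tz_j')$ converge to a measure $\lambda_\infty$. Under $\lambda_\infty$, the coordinate $y$ is uniform on $[y_*,y_*+a]$, and $y'=y+b$. We show that $(x,x')$ is uniform on $\T^2$ conditionally on $y$. Then $H_*\lambda_\infty$ is an average of measures $H_*m_{y,w}\otimes H_*m_{y+b,w'}$. It is therefore within $16\delta$ of $m\otimes m$, a contradiction.

Write $e(x)=e^{2\pi ix}$ and fix $(k,k')\in\Z^2\setminus\{0\}$. Along the $j$-th pair of orbits, the numbers $\chi_t=e(kx_t+k'x_t')$ satisfy $\chi_{t+1}=e(g_j(y_t))\chi_t$, where
\[
g_j(y)=(k+k')c_1+\frac{c_2}{\eps_j}\int_y^{y+\eps_j}\big(kf_\iota(s,w_j)+k'f_\iota(s+b_j,w_j')\big)\,ds.
\]

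\begin{claim}
Along a subsequence there are $\gamma_j>0$ with $\gamma_j/\eps_j\to\infty$ such that $(e(g_j)-1)/\gamma_j$ converges in $C^1$, on a neighborhood of $[y_*,y_*+a]$, to a function with finitely many zeros.
\end{claim}

\begin{proof}
The functions $g_j$ converge to a rational function. If it is nonconstant, take $\gamma_j=1$. Otherwise, comparing poles gives $b=0$, $k'=-k$ and $\iota(w)=\iota(w')$. Take $\gamma_j=|b_j|+|\iota(w_j)-\iota(w_j')|$, which tends to $0$. Along a subsequence, $g_j/\gamma_j$ converges in $C^1$ to a nontrivial linear combination of $\partial_yf_\iota(y,w')$ and the functions $(1+y)^{-i}$, $1\leq i\leq l$. This is a nonzero rational function, because $\partial_yf_\iota$ has a pole of order $l+2$.
\end{proof}

Let $\xi(y)$ be a smooth function vanishing near these zeros. Then $\xi_j=\xi/(e(g_j)-1)$ has $C^1$ norm $O(1/\gamma_j)$, and summation by parts gives
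\[
\frac1{h_j}\sum_{t<h_j}\xi(y_t)\chi_t=\frac1{h_j}\sum_{t<h_j}\xi_j(y_t)(\chi_{t+1}-\chi_t)=O\Big(\frac1{h_j\gamma_j}\Big)\longrightarrow0.
\]
So $\int\xi(y)e(kx+k'x')\,d\lambda_\infty=0$. Since the law of $y$ has no atoms, this proves a).

For b), fix $L$ and take a sequence of counterexamples with the same $s$. The computation above with $k'=0$ needs no assumption on $b_j$. It shows that the laws of $E^tz_j$ converge, along a subsequence, to the uniform measure on $\T\times[y_*,y_*+a]\times\{w\}$, where now $a\geq1-9\delta$. Also $E^s\to S_\varphi^s$ uniformly. The limit of the measures $\lambda$ is thus within $9\delta$ of $\Delta^s_w=\lim\Delta^s_{w_j}$, a contradiction.
\end{proof}

\section{The inductive step}\label{sec:step}

This section is devoted to the following proposition. Note that $L$ is fixed before $\kappa$ and $\cU$.

\begin{prop}\label{prop:step}
Let $(H,\varphi)$ be a $\delta$-stage, and let $L$ be as in Lemma \ref{lem:passage}. Let $\kappa>0$, and let $\cU$ be an open neighborhood of $S_\varphi$ in $\Diff(X)$. There are $G\in\Diff(X)$ preserving every $m_w$, and a $\delta/2$-admissible function $\varphi'$ of either prescribed type, such that $F=GS_{\varphi'}G^{-1}$ lies in $\cU$ and is a $\kappa$-drift of $\varphi$.

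Moreover, put $H'=HG$, and let $\cJ(z,z')$ be the law of $(H'R_\theta z,H'R_\theta z')$ with $\theta$ uniform in $\T$. Then the following hold.
\begin{itemize}
\item[i)] $\dW(H'_*m_{y,w},m)\leq4\delta$ for all $y$ and $w$.
\item[ii)] For $|t|\geq L$ and $w\in N$ there is a set $Z_{t,w}\subset\T$ of measure at most $3\delta$ such that $\cJ(z,S_{\varphi'}^tz)$ is within $C\delta$ of $m\otimes m$ whenever $z=(x,y,w)$ and $y\notin Z_{t,w}$. If $\varphi'$ is plain, $Z_{t,w}$ does not depend on $w$.
\item[iii)] If $z$ and $z'$ lie in one circle $\T\times\{(y,w)\}$, then $\cJ(z,z')$ is within $C\delta$ of a convex combination of $m\otimes m$ and the measures $\Delta^s_w$, $|s|\leq L$.
\item[iv)] Let $r>0$, and let $M\geq2$ and $s_0\geq1$ be integers. Let $a\geq0$ satisfy $\dW(\Delta^s_w,m\otimes m)\leq a$ for all $w$ and all $s_0\leq|s|\leq L$. Then every nonempty compact subset $K$ of a circle satisfies
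\[
\Leb\{\theta:H'R_\theta K\in\cB(r,M^7s_0,\delta)\}\leq C\,C_r\Big(\frac1M+Ma+M^7\delta\Big).
\]
\end{itemize}
In iii) and iv), the measures $\Delta^s_w$ are those of the stage $(H,\varphi)$.
\end{prop}

\subsection{Construction of the perturbation}
The speed $\eps$ is chosen last. The constants in $O(\eps)$ may depend on all the other choices.

\subsubsection*{Rational plateaus}
Fix disjoint closed intervals $J_1<J_2<J_3$ of positive length in $(-\delta/2,\delta/2)$, where $\varphi$ is constant. Arbitrarily close to this constant there are fractions $p_1/q_1$ and $p_2/q_2$ with $q_1,q_2>0$ and
\[
q_1p_2-q_2p_1=1;
\]
take consecutive convergents of a nearby irrational number. Add to $\varphi$ small multiples of fixed bump functions of $y$, supported in $(-\delta/2,\delta/2)$, to get a function $\psi$ with
\[
\psi=p_1/q_1\text{ on }(J_1\cup J_3)\times N,\qquad\psi=p_2/q_2\text{ on }J_2\times N.
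\]
With one more bump we arrange that $\bar\psi=\int\psi(y,w)\,dy$, which does not depend on $w$, differs from $p_2/q_2$. We take $\psi$ so close to $\varphi$ that $S_\psi\in\cU$ and $\sup|\psi-\varphi|<\kappa$.

\subsubsection*{Coordinates}
We work on $\R^2\times N$, and all maps below preserve $w$. Let $U$ and $\Sigma$ be the unit translations in $x$ and in $y$. From now on $E$ is given by \eqref{eq:E} with $\psi$ in place of $\varphi$. This does not change the orbit segments to which Lemma \ref{lem:passage} applies. Put $\Psi(y,w)=\int_0^y\psi(s,w)\,ds$ and
\[
u=q_1x+\frac{p_1y-q_1\Psi(y,w)}\eps,\qquad v=q_2x+\frac{p_2y-q_2\Psi(y,w)}\eps.
\]
These are global coordinates on each plane, with inverse
\begin{equation}\label{eq:inverse}
y=\eps(q_1v-q_2u),\qquad x=p_2u-p_1v+\Psi(y,w)/\eps,
\end{equation}
and $dx\,dy=\eps\,du\,dv$. In them, $U$, $E$ and $\Sigma$ are the translations by
\[
(q_1,q_2),\qquad(p_1,p_2),\qquad(\beta_1,\beta_2),\quad\text{where }\beta_i=(p_i-q_i\bar\psi)/\eps.
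\]
We let $\eps\to0$ along the values for which $\beta_2\in-1+q_2\Z$.

The vectors $(q_1,q_2)$ and $(p_1,p_2)$ generate $\Z^2$, and the map \eqref{eq:inverse} is Lipschitz in $(u,v)$, uniformly in $\eps\leq1$ and $w$. Hence there is $\rho\in(0,1)$, independent of $\eps$, with the following property. If $z$ and $z'$ lie in one plane, and $\|u-u'\|\leq\rho$ and $\|v-v'\|\leq\rho$, then for some $s\in\Z$
\begin{equation}\label{eq:shadow}
|y(z')-y(z)-s\eps|\leq\eps,\qquad d(HE^tz',HE^{t+s}z)\leq\delta/2\quad\text{for all }t\in\Z.
\end{equation}
In the last expression the points are projected to $X$.

\subsubsection*{The new twist}
Let $A$ be given by Lemma \ref{lem:exp} for $\delta$, $\rho$ and $L$. Put
\[
L'=L+2q_1\sup|A|,\qquad B=16L'/(c_*\delta).
\]
Let $f$ be a $\delta/2$-admissible function of the prescribed type, with $c_1=0$, $c_2=1$ and mean zero in $y$. For small $\eps$, define functions $\omega$, $D$ and $\ell$ of $(v,w)$ by
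\[
v=\omega+\eps B\int_0^\omega f(s,w)\,ds,\qquad D=\frac{Bf(\omega,w)}{q_2(1+\eps Bf(\omega,w))},\qquad\ell=\frac1\eps-q_2D.
\]
Then $\omega(v+1,w)=\omega(v,w)+1$. The function $D$ is $1$-periodic in $v$ and stays bounded in $C^\infty$ as $\eps\to0$. It has mean zero in $v$, since $D\,dv=(B/q_2)f\,d\omega$. Also
\begin{equation}\label{eq:ell}
1/\ell=\eps+\eps^2Bf(\omega,w).
\end{equation}

For a smooth function $a$ on $\T\times N$, consider the shears
\[
V_1^a(u,v)=(u,v+a(u,w)),\qquad V_2^a(u,v)=(u+a(v,w),v).
\]
They preserve area and commute with $U$ and $E$. Let $W=\Sigma V_2^D$ and $\sigma=(q_1v-q_2u)/\ell$. In the coordinates $(\sigma,\omega)$, the maps $U$ and $W$ are the translations by $(0,q_2)$ and $(1,\beta_2)$, and $E$ adds $(1/\ell,p_2)$. By \eqref{eq:ell}, the area element is $d\sigma\,d\omega/q_2$. Finally, put
\[
\hat x=(\sigma+\omega)/q_2,\qquad\hat y=\omega.
\]
In these coordinates the area element is $d\hat x\,d\hat y$. The maps $U$ and $W$ are the translations by $(1,q_2)$ and $((1+\beta_2)/q_2,\beta_2)$, which generate $\Z^2$. So $(\hat x,\hat y,w)$ identifies $(\R^2\times N)/\langle U,W\rangle$ with $X$, and $E$ becomes $S_{\varphi'}$, where
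\begin{equation}\label{eq:phi'}
\varphi'=\frac{p_2}{q_2}+\frac1{q_2\ell}=\frac{p_2+\eps+\eps^2Bf}{q_2}.
\end{equation}
This function is $\delta/2$-admissible of the prescribed type. Under the identification, $\sigma$ is a well-defined map $X\to\T$, and $R_\theta$ lifts to
\begin{equation}\label{eq:R}
(u,v)\mapsto(u-\ell\theta,v),\qquad\text{so that}\qquad\sigma\mapsto\sigma+q_2\theta.
\end{equation}

\subsubsection*{Gluing}
It remains to conjugate $W$ to $\Sigma$ while changing $E$ only slightly. The plateaus make this possible.

\begin{claim}\label{cl:glue}
Let $J$ be one of $J_1,J_2,J_3$, with $\psi=p_i/q_i$ on $J\times N$. Let $a$ have mean zero in its first variable and stay bounded in $C^\infty$ as $\eps\to0$. There is an area-preserving diffeomorphism $Q$ of $\R^2\times N$ that commutes with $U$, moves $y$ by $O(\eps)$, equals $V_i^a$ on one prescribed side of the strip $\{y\in J\}$, and equals the identity on the other side. The map $QEQ^{-1}$ equals $E$ outside this strip and is $O(\eps)$-close to $E$ in every $C^k$ norm.
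\end{claim}

\begin{proof}
On the strip, the coordinate preserved by $V_i^a$ equals $q_ix+c$. The constant $c$ does not depend on $w$, because $\Psi$ does not depend on $w$ for $|y|\leq\delta/2$. So, at points which stay in the strip,
\[
V_i^a(x,y,w)=(x,y+\eps b(x,w),w),\qquad b(x,w)=\pm q_ia(q_ix+c,w).
\]
The function $b$ has a primitive $\tilde b$ in $x$ that is $1$-periodic and bounded in $C^\infty$. Let $\chi(y)$ be smooth, equal to $1$ on the prescribed side of the middle third of $J$ and to $0$ on the other side. Let $\Phi$ be the time-$\eps$ map of the divergence-free vector field
\[
-\chi'(y)\tilde b(x,w)\,\partial_x+\chi(y)b(x,w)\,\partial_y.
\]
It is $O(\eps)$-close to the identity in every $C^k$ norm. Except within $O(\eps)$ of their endpoints, it equals $V_i^a$ over one outer third of $J$ and the identity over the other. Glue $\Phi$ to these two maps there, and call the result $Q$.

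On each cylinder $\T\times\R\times\{w\}$, the map $Q$ induces a proper local diffeomorphism, hence a covering. So $Q$ is a diffeomorphism. The assertions on $QEQ^{-1}$ hold because $V_i^a$ commutes with $E$.
\end{proof}

Let $A_*(u)=A(u+\beta_1)$, so that $V_1^{A_*}=\Sigma^{-1}V_1^A\Sigma$. Claim \ref{cl:glue} provides
\begin{itemize}
\item $Q_1$, equal to $V_1^{A_*}$ below $J_1$ and to the identity above it;
\item $Q_2$, equal to $V_2^D$ below $J_2$ and to the identity above it;
\item $Q_3$, equal to the identity below $J_3$ and to $V_1^A$ above it.
\end{itemize}
Put $P_0=Q_3Q_1Q_2$. Then $P_0=V_1^A$ for $y\geq2\delta/3$, and $P_0=\Sigma^{-1}V_1^AW$ for $y\leq-2\delta/3$. Since $\sigma=y(1+O(\eps))$, the formulas
\[
P=\Sigma^kP_0W^{-k}\quad\text{on }\{|\sigma-k|<2/3\},\qquad k\in\Z,
\]
agree on overlaps. They define an area-preserving local diffeomorphism with $PU=UP$ and $PW=\Sigma P$, such that
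\begin{equation}\label{eq:P}
y\circ P=\sigma+O(\eps)\ \text{ everywhere},\qquad P=V_1^A\ \text{ on }\{3\delta/4\leq\sigma\leq1-3\delta/4\}.
\end{equation}
As in the claim, $P$ is a diffeomorphism by properness. Let $G\in\Diff(X)$ be the induced map from $(\R^2\times N)/\langle U,W\rangle$ to $(\R^2\times N)/\langle U,\Sigma\rangle$. It preserves every $m_w$, and $F=GS_{\varphi'}G^{-1}$ lifts to $PEP^{-1}$.

Near the strip over $J_i$, the factors of $P_0$ to the left of $Q_i$ are the identity, and those to its right agree with maps commuting with $E$. So $F$ is given by $Q_iEQ_i^{-1}$ there, and $F=E$ outside the three strips. Hence $F\to S_\psi$ in $C^\infty$ as $\eps\to0$, and $F\in\cU$ for small $\eps$. The map $S_{\varphi'}^t$ adds $t/\ell$ to $\sigma$. By \eqref{eq:ell} and \eqref{eq:P}, $F^t$ therefore adds $t\eps+O(\eps)$ to $y$ for $0\leq t\leq1/\eps$. Thus $F$ is a $\kappa$-drift of $\varphi$.

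\subsection{Proof of Proposition \ref{prop:step}}
It remains to verify i)--iv). None of the smallness conditions on $\eps$ below depends on $t,r,M,s_0$, or on the points and sets considered.

\begin{proof}[Proof of i)]
The measure $G_*m_{y,w}$ is $F$-invariant. We may assume from the start that $\kappa$ is as small as we wish. By Lemma \ref{lem:balanced}, $H'_*m_{y,w}$ is then within $\delta+3\delta$ of $m$.
\end{proof}

Call two points of $X$ \textit{far} if their $y$-coordinates lie in $I_\delta$ and differ by at least $L\eps$.

\begin{claim}\label{cl:far}
Let $z,z'$ lie in one circle. Suppose that $GR_\theta z$ and $GR_\theta z'$ are far whenever both have $y$-coordinate in $I_\delta$. Then $\cJ(z,z')$ is within $C\delta$ of $m\otimes m$. This applies in particular if $\|\sigma(z)-\sigma(z')\|>\delta$.
\end{claim}

\begin{proof}
The law of $(GR_\theta z,GR_\theta z')$ is $F$-invariant. It is therefore the average of the empirical measures of the $F$-orbit segments of length $\lfloor\delta/\eps\rfloor$ starting at these pairs. By \eqref{eq:R} and \eqref{eq:P}, both $y$-coordinates lie in $[\delta,1-2\delta]$ with probability at least $1-8\delta$. In that case $F=E$ along the segment, and Lemma \ref{lem:passage} a) applies. The last assertion also follows from \eqref{eq:R} and \eqref{eq:P}.
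\end{proof}

\begin{proof}[Proof of ii)]
Let $|t|\geq L$. Suppose that $Gz$ and $F^tGz$ have $y$-coordinates in $I_\delta$ and are not far. By \eqref{eq:P}, they have lifts to $\{y\in I_\delta\}$ of the form $V_1^A\zeta$ and $V_1^AW^{-k}E^t\zeta$, with $k\in\Z$. If $k=0$, their $y$-coordinates differ by exactly $t\eps$, so they are far. Hence $k\neq0$. By \eqref{eq:inverse}, the difference of their $y$-coordinates, divided by $\eps$, is within $2q_1\sup|A|$ of $t-k\ell$. So $|t-k\ell|<L'$, and consequently
\[
|t|\geq1/(2\eps),\qquad\|t/\ell\|<2\eps L'.
\]
The function $\ell$ is constant on the circle of $z$. By \eqref{eq:ell} and Claim \ref{cl:far}, we may take $Z_{t,w}=\emptyset$ if $|t|<1/(2\eps)$, and otherwise
\[
Z_{t,w}=\{y\in\T:\|t\eps+t\eps^2Bf(y,w)\|<2\eps L'\}.
\]
This set does not depend on $w$ when $f$ is plain. Put $b=|t|\eps^2B\geq\eps B/2$. On $I_{\delta/2}$, the function inside the norm is monotone, with speed between $c_*b$ and $b/c_*$. Therefore
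\[
\Leb(Z_{t,w})\leq\delta+\Big(\frac b{c_*}+2\Big)\frac{4\eps L'}{c_*b}\leq\delta+\frac{4\eps L'}{c_*^2}+\frac{16L'}{c_*B}\leq3\delta.\qedhere
\]
\end{proof}

Call a nonempty compact subset $K$ of a circle \textit{narrow} if $\|\sigma-\sigma_0\|\leq\delta$ on $K$ for some $\sigma_0\in\T$. For such a set, put
\[
\Theta=\{\theta\in\T:\sigma_0+q_2\theta\in[3\delta,4\delta]\bmod1\},\qquad h=\lfloor(1-8\delta)/\eps\rfloor,\qquad K_\theta=GR_\theta K.
\]
For $\theta\in\Theta$, the set $K_\theta$ lies in $\{3\delta/2\leq y\leq6\delta\}$, so $F^t=E^t$ on it for $0\leq t\leq h$. Lemma \ref{lem:passage} applies, with this $h$, to all points with $y\in[\delta,7\delta]$. If $\alpha$ is the value of $\varphi'$ on the circle, then $F^tGR_\theta=GR_{\theta+t\alpha}$ on $K$. The next claim says that these orbit segments account for most rotations of $K$.

\begin{claim}\label{cl:average}
Let $\theta$ and $t$ be independent and uniform in $\Theta$ and $\{0,\dots,h-1\}$. Then Lebesgue measure on $\T$ dominates $1-9\delta$ times the law of $\theta+t\alpha$.
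\end{claim}

\begin{proof}
We have $\Leb(\Theta)=\delta$, and $q_2\alpha=1/\ell\bmod1$ by \eqref{eq:phi'}. Since $h/\ell<1-\delta$, each point of $\T$ belongs to at most $\delta\ell+1$ of the sets $\Theta+t\alpha$. The density of the law is thus at most $(\delta\ell+1)/(\delta h)$, which tends uniformly to $1/(1-8\delta)$ as $\eps\to0$.
\end{proof}

\begin{claim}\label{cl:dichotomy}
Let $K$ be narrow and $M\geq2$. For all $\theta\in\Theta$ outside a proportion at most $4M^3\delta$, one of the following holds:
\begin{itemize}
\item[a)] $K_\theta$ contains $M$ pairwise far points;
\item[b)] $K_\theta$ is the union of at most $(M-1)^2$ classes, such that any two points of one class satisfy \eqref{eq:shadow} for some $s\in\Z$.
\end{itemize}
\end{claim}

\begin{proof}
Let $[\theta_0,\theta_0+\delta/q_2]$ be one of the arcs of $\Theta$. Lift $R_{\theta_0}K$ to a set $\tilde K\subset\{2\delta\leq\sigma\leq4\delta\}$. The $v$-coordinates of its points differ by integers. For $\theta$ in the arc put $\tau=-\ell(\theta-\theta_0)$. By \eqref{eq:R} and \eqref{eq:P}, the set $K_\theta$ is the projection of
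\[
\{(u+\tau,\,v+A(u+\tau)):(u,v)\in\tilde K\}.
\]
By \eqref{eq:inverse}, such a point has
\[
y/\eps=q_1\big(b+A(u+\tau)\big)-q_2\tau,\qquad\text{where }b=v-q_2u/q_1.
\]
Apply Lemma \ref{lem:exp} to the set of pairs $(u\bmod1,b)$. Its two alternatives give a) and b) respectively. As $\theta$ runs over the arc, $\tau$ runs over an interval of length $\delta\ell/q_2\geq1$. So the exceptional proportion is at most twice $2M^3\delta$.
\end{proof}

\begin{proof}[Proof of iii)]
If $\|\sigma(z)-\sigma(z')\|>\delta$, use Claim \ref{cl:far}. Otherwise $\{z,z'\}$ is narrow. By Claim \ref{cl:average}, $\cJ(z,z')$ is within $9\delta$ of the average over $\theta\in\Theta$ of the laws $\lambda_\theta$ of $(HE^tGR_\theta z,HE^tGR_\theta z')$, with $t$ uniform in $\{0,\dots,h-1\}$. Apply Claim \ref{cl:dichotomy} with $M=2$. In case a), $\lambda_\theta$ is within $17\delta$ of $m\otimes m$. In case b), by \eqref{eq:shadow}, we may replace the second point by the image of the first under some $E^s$, at a cost of $\delta$. By Lemma \ref{lem:passage}, $\lambda_\theta$ is then within $C\delta$ of $m\otimes m$ if $|s|>L$, and of $\Delta^s_w$ otherwise.
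\end{proof}

\begin{proof}[Proof of iv)]
We first show that a narrow set $K$ satisfies
\begin{equation}\label{eq:narrow}
\Leb\{\theta:H'R_\theta K\in\cB(r,M^3s_0,\delta)\}\leq9\delta+4M^3\delta+C_r(C\delta+a+1/M).
\end{equation}
Fix $\theta\in\Theta$ that is not exceptional in Claim \ref{cl:dichotomy}. By Claim \ref{cl:average}, it suffices to bound by $C_r(C\delta+a+1/M)$ the proportion of $t\in[0,h)$ with $HE^tK_\theta\in\cB(r,M^3s_0,\delta)$. In case a), this follows from Lemma \ref{lem:passage} a) and Lemma \ref{lem:sample}.

In case b), choose a base point $z_0$ in each class. Label each point $z$ of the class by an integer $s(z)$ for which $(z_0,z)$ satisfies \eqref{eq:shadow}. Two points with the same class and label have images under $HE^t$ at distance at most $\delta$, for all $t$. So if every class has fewer than $Ms_0$ labels, $HE^tK_\theta$ never lies in $\cB(r,M^3s_0,\delta)$.

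Otherwise some class contains points $z_1,\dots,z_M$ whose labels are at least $s_0$ apart. With $t$ uniform, the law of $(HE^tz_i,HE^tz_j)$ is within $\delta$ of that of $(HE^{t+s(z_i)}z_0,HE^{t+s(z_j)}z_0)$. For $i\neq j$, Lemma \ref{lem:passage} puts the latter within $C\delta$ either of $m\otimes m$ or of some $\Delta^s_w$ with $s_0\leq|s|\leq L$. In both cases it is within $C\delta+a$ of $m\otimes m$. Lemma \ref{lem:sample} now gives \eqref{eq:narrow}.

Finally, let $K$ be any nonempty compact subset of a circle. If it contains $M$ points whose $\sigma$-values are more than $\delta$ apart, then Claim \ref{cl:far} and Lemma \ref{lem:sample} give the bound $C_r(C\delta+1/M)$. Otherwise $K$ is the union of fewer than $M$ narrow sets. Apply \eqref{eq:narrow} to each of them, with $M^2$ in place of $M$, and use \eqref{eq:union}.
\end{proof}

\section{Some diffeomorphisms are IC-rigid}\label{sec:proofs}

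\subsection{Construction of $T$}
Let $\cV_0\subset\Diff(X)$ be an open set containing a conjugate of a translation of $\T^2$. Fix a complete metric on $\Diff(X)$, and put $\delta_n=2^{-n}/100$. We construct $\delta_n$-stages $(H_n,\varphi_n)$, with $\varphi_n$ plain for even $n$ and separating for odd $n$, and open sets $\cV_n$ containing
\[
T_n=H_nS_{\varphi_n}H_n^{-1}.
\]
For even $n$ we also require
\begin{equation}\label{eq:tori}
\dW((H_n)_*m_w,m)\leq\delta_{n+1}\qquad\text{for all }w\in N.
\end{equation}
We write $\Delta^s_{n,w}$ for the measures $\Delta^s_w$ of the $n$-th stage.

\subsubsection*{The first stage}
Approximate the translation by a rational one and conjugate by an element of $\mathrm{SL}_2(\Z)$. This gives $HR_cH^{-1}\in\cV_0$ for some $H\in\Diff(X)$ and $c\in\R$. The maps $\Gamma$ of Lemma \ref{lem:loop} commute with $R_c$, so we may assume that $H$ satisfies \eqref{eq:tori} with $n=0$.

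Let $H_0$ be $H$ composed on the right with an element of $\mathrm{SL}_2(\Z)$ whose first column is $(j,1)$. Then $H_0R_{c/j}H_0^{-1}$ is the conjugate by $H$ of the translation by $(c,c/j)$, so it lies in $\cV_0$ for large $j$. Closed lines in the direction $(j,1)$ equidistribute uniformly in $\T^2$ as $j\to\infty$. So for large $j$ the measures $(H_0)_*m_{y,w}$ are within $8\delta_0$ of $m$. Take for $\varphi_0$ the sum of $c/j$ and a small nonzero multiple of a plain $\delta_0$-admissible function.

\subsubsection*{From one stage to the next}
Given $(H_n,\varphi_n)$, choose $L_n$ as in Lemma \ref{lem:passage}, with $L_n>L_{n-1}$ if $n\geq1$. Choose $\kappa_n$ by Lemma \ref{lem:balanced} a) for the spaces $\K(X),X,\dots,X^{n+1}$ and for $\gamma=\delta_n^2/(1+\mathrm{Lip}(H_n))$. Let $\cU_n$ be an open neighborhood of $T_n$, of diameter less than $\delta_n$ and with closure in $\cV_n$, such that every $T\in\cU_n$ satisfies
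\begin{equation}\label{eq:close}
d(T^sz,T_n^sz)\leq\delta_n\qquad\text{for all }z\in X,\ |s|\leq L_n.
\end{equation}
Apply Proposition \ref{prop:step} with $L_n$, $\kappa_n$ and $H_n^{-1}\cU_nH_n$, to get $H'$ and $\varphi_{n+1}=\varphi'$. Let $\cV_{n+1}$ be the open set of those $T\in\cU_n$ for which $H_n^{-1}TH_n$ is a $\kappa_n$-drift of $\varphi_n$. It contains $H'S_{\varphi'}H'^{-1}$.

If $n+1$ is odd, put $H_{n+1}=H'$. This gives a $\delta_{n+1}$-stage by i) and \eqref{eq:tori}, since $G$ preserves every $m_w$.

If $n+1$ is even, put $H_{n+1}=H'\Gamma$, with $\Gamma$ from Lemma \ref{lem:loop}. Since $\varphi'$ is plain, $\Gamma$ commutes with $S_{\varphi'}$, so $T_{n+1}=H'S_{\varphi'}H'^{-1}$ does not depend on $\Gamma$. The map $\Gamma$ permutes the measures $m_{y,w}$ and preserves $y$, so i) still holds. Choose $\Gamma$ so that \eqref{eq:tori} holds for $n+1$, and so that $\Delta^s_{n+1,w}$ is within $\delta_{n+1}$ of $\Delta(T_{n+1}^s)$ for all $w$ and all $|s|\leq L_n$. For $|s|\geq L_n$, both measures are within $C\delta_n$ of $m\otimes m$ by ii), because the exceptional set of $y$ does not depend on $w$.

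\subsubsection*{The limit}
The maps $T_n$ converge to some $T\in\Diff(X)$, which lies in every $\cU_n$ and every $\cV_n$. In particular $T\in\cV_0$, and \eqref{eq:close} holds for all $n$. Together with the previous paragraph this gives
\begin{equation}\label{eq:offdiag}
\dW(\Delta^s_{n,w},\Delta(T^s))\leq C\delta_n\qquad\text{for even }n\geq2,\ |s|\leq L_n,\ w\in N.
\end{equation}
Let $\nu$ be a $T$-invariant probability measure on $\K(X)$ or $X^k$. By the choice of $\kappa_n$, for all large $n$ there is a balanced $S_{\varphi_n}$-invariant measure $\nu_n$ with
\begin{equation}\label{eq:approx}
\dW((H_n^{-1})_*\nu,\nu_n)\leq\delta_n^2,\qquad\dW(\nu,(H_n)_*\nu_n)\leq\delta_n.
\end{equation}

\begin{lem}\label{lem:mixing}
The map $T$ is uniquely ergodic, minimal and mixing.
\end{lem}

\begin{proof}
By \eqref{eq:approx} and Lemma \ref{lem:balanced} b), an invariant measure on $X$ is within $4\delta_n$ of $m$ for all large $n$. So $T$ is uniquely ergodic, and it is minimal because $m$ has full support. Averaging ii) over all circles gives $\dW(\Delta(T_{n+1}^t),m\otimes m)\leq C\delta_n$ for $|t|\geq L_n$. By \eqref{eq:close}, a bound of the same form holds for $\Delta(T^t)$ when $L_n\leq|t|\leq L_{n+1}$. Hence $\Delta(T^t)\to m\otimes m$ as $|t|\to\infty$.
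\end{proof}

\subsection{Proof of Theorems \ref{mainA} and \ref{mainC}}
Fix $r>0$ and $M\geq2$. By mixing, there is $s_0\geq1$ with $\dW(\Delta(T^s),m\otimes m)\leq M^{-4}$ for $|s|\geq s_0$. We show that every IRC $\nu$ and every $\eta>0$ satisfy
\begin{equation}\label{eq:goal}
\nu(\cB)\leq C\,C_r/M,\qquad\text{where }\cB=\cB(2r,M^{15}s_0,2\eta).
\end{equation}
Since $s_0$ does not depend on $\nu$ or $\eta$, both theorems then follow from Proposition \ref{prop:criterion}.

Let $n$ be large and odd, so that $\varphi_n$ is separating, and let $\nu_n$ be as in \eqref{eq:approx}. Call a compact set $Y\subset\T\times N$ \textit{good} if either it contains $M$ points that are pairwise nonresonant for $\varphi_n$, or it has fewer than $M$ points and $\varphi_n$ is irrational at each of them. The good sets form an analytic, hence universally measurable, subset of $\K(\T\times N)$.

\begin{lem}\label{lem:good}
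We have $\nu_n\{K:\pi(K)\text{ is good}\}\geq1-2M\delta_n$.
\end{lem}

\begin{proof}
Given $Y$, choose $M$ of its points, or all of them if there are fewer. Their translates by $s$ all lie in $I_{\delta_n}\times N$, except for a set of $s$ of measure at most $2M\delta_n$. By Lemma \ref{lem:nonres}, $Y+s$ is good for almost every remaining $s$. Since $\nu_n$ is balanced, Fubini's theorem gives the result.
\end{proof}

\begin{lem}\label{lem:frequency}
If $\pi(K)$ is good, then the set of $t\geq0$ with $H_nS_{\varphi_n}^tK\in\cB$ has upper density at most $C\,C_r/M+o(1)$, where $o(1)\to0$ as $n\to\infty$, uniformly in $K$.
\end{lem}

\begin{proof}
Suppose that $z_1,\dots,z_M\in K$ have pairwise nonresonant projections. The orbit of this tuple under $S_{\varphi_n}$ is an orbit of a translation of $\T^M$, so it equidistributes for some measure. Each two-coordinate marginal of this measure is a product of two circle measures, so its image under $H_n$ is within $16\delta_n$ of $m\otimes m$. The closure of the set of tuples that are not $2r$-dense consists of tuples that are not $r$-dense. By Lemma \ref{lem:sample}, the upper density is at most $C_r(16\delta_n+1/M)$.

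In the other case, $K$ is the union of fewer than $M$ compact sets $K_i$, each contained in a circle that $S_{\varphi_n}$ rotates irrationally. By \eqref{eq:union}, \eqref{eq:closure} and equidistribution, the upper density is at most
\[
\sum_i\Leb\{\theta:H_nR_\theta K_i\in\cB(r,M^{14}s_0,\eta)\}.
\]
For large $n$ we have $\delta_{n-1}\leq\eta$. Apply Proposition \ref{prop:step} iv) to the step from $n-1$ to $n$, with $M^2$ in place of $M$. By \eqref{eq:offdiag}, we may take $a=M^{-4}+C\delta_{n-1}$. Each term is then at most $C\,C_rM^{-2}+o(1)$.
\end{proof}

By the two lemmas and Birkhoff's theorem, $(H_n)_*\nu_n(\cB)\leq C\,C_r/M+o(1)$ along odd $n$. The set $\cB$ is open and $(H_n)_*\nu_n\to\nu$, so \eqref{eq:goal} follows. \qed

\subsection{Proof of Theorem \ref{mainB}}
In view of Lemma \ref{lem:mixing}, it remains to treat self-joinings and finite random sets.

\begin{lem}\label{lem:two}
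Every ergodic $2$-fold self-joining $\nu$ of $T$ equals $m\otimes m$ or some $\Delta(T^s)$.
\end{lem}

\begin{proof}
Let $n$ be large and odd, and disintegrate the measure $\nu_n$ of \eqref{eq:approx} over $(\T\times N)^2$. Almost all conditional measures are $S_{\varphi_n}$-invariant. Since $\nu_n$ is balanced, Lemma \ref{lem:nonres} shows that, outside a set of mass at most $4\delta_n$, the two base points are either nonresonant, or equal with an irrational value of $\varphi_n$.

In the first case the conditional measure is a product of two circle measures. In the second it is invariant under every $R_\theta$, so its image under $H_n$ is an average of measures $\cJ(z,z')$. By Proposition \ref{prop:step} iii), \eqref{eq:offdiag} and \eqref{eq:approx}, $\nu$ is within $C\delta_n$ of the convex hull of
\[
\{m\otimes m\}\cup\{\Delta(T^s):s\in\Z\}.
\]
This countable set is compact by mixing. So its closed convex hull, which contains $\nu$, consists of countable convex combinations of its elements. An ergodic measure of this form is one of the elements.
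\end{proof}

\begin{lem}\label{lem:pid}
A $k$-fold self-joining $\nu$ of $T$ with pairwise independent coordinates equals $m^{\otimes k}$.
\end{lem}

\begin{proof}
Under $(H_n^{-1})_*\nu$, each difference $y_i-y_j$ with $i\neq j$ is uniform in $\T$. Test the first inequality of \eqref{eq:approx} against the $(2/\delta_n)$-Lipschitz function $\max(0,1-\|y_i-y_j\|/\delta_n)$. This gives $\nu_n\{y_i=y_j\}\leq3\delta_n$. Since $\nu_n$ is balanced, Lemma \ref{lem:nonres} shows that the $k$ base points are nonresonant outside a set of mass at most $Ck^2\delta_n$. Over such points the conditional measure is a product of $k$ circle measures. Hence $\dW(\nu,m^{\otimes k})\leq Ck^2\delta_n$ for all large $n$.
\end{proof}

Consider an ergodic $k$-fold self-joining. Group its coordinates into blocks, two coordinates being in one block when they are almost surely related by a fixed power of $T$. The two-coordinate marginals are ergodic. So representatives of the blocks are pairwise independent by Lemma \ref{lem:two}, and independent by Lemma \ref{lem:pid}. Thus $T$ has minimal self-joinings of all orders.

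Finally, let $\nu$ be an ergodic IRC other than the point mass at $X$. By Theorem \ref{mainA}, it is carried by the sets of some fixed finite cardinality $k$. Ordering the points uniformly at random lifts $\nu$ to an invariant measure on $X^k$, almost every ergodic component of which still projects to $\nu$. By unique ergodicity such a component is a self-joining, so $\nu$ has the form stated in Theorem \ref{mainB}. Conversely, each measure of that form is a factor of some $(X^k,m^{\otimes k},T)$, and is ergodic because $T$ is mixing. \qed

\begin{thebibliography}{BGH}

\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem[BGH]{BGH} P. Berger, N. Gourmelon and M. Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, Invent. Math. \textbf{239} (2025).

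\bibitem[FH]{FH} A. Fathi and M. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque \textbf{49} (1977), 37--59.

\bibitem[Fa1]{Fa1} B. Fayad, \emph{Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 437--468.

\bibitem[Fa2]{Fa2} B. Fayad, \emph{Rank one and mixing differentiable flows}, Invent. Math. \textbf{160} (2005), 305--340.

\bibitem[FK]{FK} B. Fayad and A. Katok, \emph{Constructions in elliptic dynamics}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1477--1520.

\bibitem[FS]{FS} A. Fish and S. Sanadhya, \emph{Criterion for Glasner property and IC-rigidity for actions on homogeneous space}, arXiv:2611.20816.

\bibitem[GW]{GW} S. Glasner and B. Weiss, \emph{On the construction of minimal skew products}, Israel J. Math. \textbf{34} (1979), 321--336.

\bibitem[KKL]{KKL} A. Kanigowski, K. Kasprzak and M. Lorenzo-Laguno, \emph{IC-rigidity for abelian actions}, arXiv:2609.36397.

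\bibitem[Ka]{Kato} H. Kato, \emph{Continuum-wise expansive homeomorphisms}, Canad. J. Math. \textbf{45} (1993), 576--598.

\bibitem[Ki]{King} J. King, \emph{Joining-rank and the structure of finite rank mixing transformations}, J. Analyse Math. \textbf{51} (1988), 182--227.

\bibitem[KS1]{KS1} B. Kra and S. Schmieding, \emph{Invariant random compacts}, arXiv:2605.03993.

\bibitem[KS2]{KS2} B. Kra and S. Schmieding, \emph{IC-rigidity and generalizations of a theorem of Mahler}, arXiv:2611.05607.

\bibitem[Sc]{Sch} S. Schmieding, \emph{Invariant random compacts for $\times p,\times q$ on the circle}, arXiv:2611.16008.

\bibitem[Yo]{Yoccoz} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque \textbf{231} (1995).

\end{thebibliography}

\end{document}
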